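\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[QR mappings omitting points]{Quasiregular mappings omitting points\\ on higher Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Heinonen and Holopainen, a non-constant quasiregular self-mapping of the Heisenberg group $\Hn$ omits at most finitely many points. We prove that this is sharp for every $n\ge2$: each finite set is exactly the omitted set of such a mapping.

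We first construct Latt\`es mappings on all sub-Riemannian spheres. The conformal trap method factors these into branched covers with small support, which allows us to prescribe the local scale and size of a quasiregular mapping into the sphere. The unwanted preimages are then cancelled in pairs by a contact surgery.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{distortion} of a continuous mapping $f$ between metric spaces is
\[
H(x,f)=\limsup_{r\to0}\frac{\sup_{d(x,y)\le r}d(fx,fy)}{\inf_{d(x,y)=r}d(fx,fy)}.
\]
Following F\"assler, Lukyanenko and Peltonen \cite{FLP}, we call a non-constant mapping between sub-Riemannian manifolds \emph{quasiregular} (QR) if it is discrete, open and sense-preserving, its distortion is locally bounded and essentially bounded, and its branch set is null and has null image. We consider the Heisenberg group $\Hn$, of dimension $2n+1$, and its conformal compactification, the sphere $\Sp=\Sp^{2n+1}$. Both carry their Carnot--Carath\'eodory distances.

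Rickman \cite{R1} proved that a non-constant QR mapping of $\R^m$ omits only finitely many points. For $m\ge3$ every finite set can be omitted. This was shown by Zorich \cite{Zo} for one point, by Rickman \cite{R2} for $m=3$, and by Drasin and Pankka \cite{DP} in general.

Heinonen and Holopainen \cite{HH} extended Rickman's finiteness theorem to $\Hn$; see also \cite{MV}. The Euclidean examples do not carry over, since they are piecewise linear and a QR mapping of $\Hn$ has to preserve the contact structure. The problem of omitting a single point is recorded for the first Heisenberg group in \cite{FLT}, and we know of no earlier example with $n\ge2$. We prove:

\begin{thm}\label{t:main}
Let $n\ge2$ and let $P\subset\Sp^{2n+1}$ be finite and nonempty. There is a quasiregular mapping $f\colon\Hn\to\Sp^{2n+1}$ whose image is $\Sp^{2n+1}\setminus P$. In particular, every finite subset of $\Hn$ is the omitted set of a quasiregular self-mapping of $\Hn$.
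\end{thm}

The mapping is locally Lipschitz and smooth outside a closed null set, so it also satisfies the analytic definition of \cite{Da}. Composing with a covering gives the same statement for lens spaces as targets. The hypothesis $n\ge2$ is used in Lemma \ref{l:flows}(4) and in \S\ref{ss:discrete}; we do not treat $n=1$.

The proof starts from a periodic mapping, which is of independent interest. Recall that a non-injective mapping is \emph{uniformly quasiregular} (UQR) if its iterates are QR with a common distortion bound. The UQR mappings of spheres in \cite{BFP,FLP} have Cantor Julia sets. The following are counterparts of Mayer's Latt\`es mappings \cite{Ma}.

\begin{thm}\label{t:lattes}
For every $n\ge1$ there are a discrete cocompact group $\Gamma$ of isometries of $\Hn$, a QR mapping $F\colon\Hn\to\Sp$ whose fibres are the orbits of $\Gamma$, and a UQR mapping $L\colon\Sp\to\Sp$ such that
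\[
L\circ F=F\circ\delta_2 ,
\]
where $\delta_2$ is the dilation by $2$. The Julia set of $L$ is the whole sphere.
\end{thm}

The main tool is the conformal trap of Iwaniec and Martin \cite{IM}, in the sub-Riemannian form of \cite{BFP,FLP}. One makes a mapping conformal on a small ball by cutting off the potential of a contact flow, and then turns the ball inside out. We use this to factor a branched cover into mappings with small support. The factors can be switched on one at a time, and so we can pass from $F$ to $F\circ\delta_2$ across a wall of bounded thickness.

Several other ideas are borrowed. Tracts with a common boundary go back to \cite{R2,DP}; see also \cite{PW}. The surgery in \S\ref{s:cancel} is a form of the Montesinos trick \cite{Mo}, with a Weinstein handle \cite{We} in place of a band; compare Avdek's sums along Liouville hypersurfaces \cite{Av}. Smoothings of the symplectic form on a symmetric product appear in \cite{Pe}. In \S\ref{s:lattes} we keep the form and change the smooth structure.

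The paper is organized as follows. The factorization is proved in \S\ref{s:qr} and Theorem \ref{t:lattes} in \S\ref{s:lattes}. In \S\ref{s:cancel} we cancel two preimages against each other, and \S\ref{s:tracts} provides the geometry needed to pair up all preimages. Theorem \ref{t:main} is proved in \S\ref{s:proof}.

\section{Quasiregular mappings and conformal traps}\label{s:qr}

We write $\Hn=\C^n\times\R$, with contact form $dt+\eta_0$, where
\[
\eta_0=\tfrac12\sum(x_j\,dy_j-y_j\,dx_j),\qquad \omega_0=d\eta_0 .
\]
The dilations are $\delta_r(z,t)=(rz,r^2t)$, the Kor\'anyi norm is $\|\cdot\|$, and $Q=2n+2$. We identify $\Sp$ conformally with $\Hn\cup\{\infty\}$. A \emph{round ball} is a conformal image of $\{\|\cdot\|\le1\}$. Contactomorphisms are smooth and preserve the coorientation.

\subsection{Admissible mappings}

We work with a variant of the radially bilipschitz mappings of \cite{FLP}.

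\begin{defi}
A continuous, discrete and open mapping $f$ between open subsets of $\Hn$ or $\Sp$ is \emph{admissible} if:
\begin{enumerate}
\item for every compact set there is $c\ge1$ such that, for $x$ in this set and $y$ close enough to $x$,
\[
c^{-1}d(x,y)\le d(fx,fy)\le c\,d(x,y);
\]
\item $f$ is a local contactomorphism outside a closed null set of topological dimension at most $2n-1$. Points outside this set are called \emph{regular}.
\end{enumerate}
\end{defi}

Admissibility is a local property. It passes to compositions and to inverses of homeomorphisms. The regular points of a domain form a connected set. An admissible mapping is sense-preserving and locally Lipschitz, so its non-regular values form a null set. Since $H(x,f)\le c^2$, it is QR as soon as its distortion is globally bounded.

\begin{example}\label{e:wind}
The mapping $(z_0,z')\mapsto(z_0^2/(\sqrt2\,|z_0|),z')$ of $\C^{n+1}$ preserves $\eta_0$ and is homogeneous. It therefore induces a double cover $w\colon\Sp\to\Sp$, branched along $Z_w=\{z_0=0\}$. This is a multi-twist map of \cite{FLP} in one variable. It preserves and lifts horizontal curves and changes their lengths by a bounded factor. Hence it induces a bilipschitz homeomorphism from the quotient of $\Sp$ by $z_0\mapsto-z_0$ onto $\Sp$, and is admissible.
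\end{example}

\subsection{Contact flows}

We collect the standard facts that we need. The first three are proved by cutting off potentials; see \cite[\S2.6]{Ge} for (1) and (3), and \cite{Ba} for (2). The last is Gromov's h-principle for subcritical isotropic embeddings \cite[Chapter 7]{CE}; its formal obstructions vanish because $n\ge2$. \emph{Isotropic} arcs are smooth embedded horizontal arcs.

\begin{lemma}\label{l:flows}
Let $O\subset\Sp$ be a domain.
\begin{enumerate}
\item Finitely many germs of contactomorphisms of $O$, with distinct sources and distinct targets, are realized by the end of a compactly supported contact isotopy of $O$.
\item Given an open cover of $O$, the end of such an isotopy is a finite composition of contactomorphisms, each compactly supported in a member of the cover.
\item An isotopy of compact isotropic arcs, or of closed contact submanifolds, extends to a contact isotopy supported near its track.
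\item Let $n\ge2$ and let $O$ be simply connected. Two compact isotropic arcs in $O$ that agree near their endpoints are related by a compactly supported contact isotopy of $O$ that is stationary near the endpoints.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:extend}
Let $j\colon O\to\Sp$ be an admissible embedding and let $B\subset O$ be a round ball. There is an admissible homeomorphism of $\Sp$ that agrees with $j$ on $B$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:flows}(1), $j$ agrees on a small ball $B'\subset B$ with a contactomorphism $\psi$ of $\Sp$. Cutting off a conformal flow gives a contactomorphism $\sigma$, compactly supported in $O$, with $\sigma(B)\subset B'$. Extend $j\sigma^{-1}j^{-1}$ by the identity. Then $(j\sigma^{-1}j^{-1})\psi\sigma$ equals $j$ on $B$.
\end{proof}

\subsection{Traps and walls}

A self-mapping of $\Sp$ is \emph{supported in} an open set $U$ if it is the identity outside a compact subset of $U$. It need not map $U$ into itself.

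\begin{prop}\label{p:trap}
Let $g\colon\Sp\to\Sp$ be admissible and let $\varepsilon>0$. Then $g$ is a finite composition of admissible mappings, each supported in a set of diameter less than $\varepsilon$.
\end{prop}

\begin{proof}
Near a regular point, $g$ agrees with the end $\psi$ of a contact isotopy. Thus $\psi^{-1}g$ is the identity on a small ball. Let $\chi$ be a map from a conformal flow that takes the complement of this ball to a set of diameter less than $\varepsilon$. Then $\beta=\chi\psi^{-1}g\chi^{-1}$ has small support, and $g=\psi\chi^{-1}\beta\chi$. Apply Lemma \ref{l:flows}(2) to $\psi$ and $\chi^{\pm1}$.
\end{proof}

\begin{defi}\label{d:bubble}
A \emph{bubble} in a domain $O$ is a mapping $\beta=\psi w\chi$, with contactomorphisms $\psi$ and $\chi$, that is supported in $O$ and whose \emph{locus} $\psi(Z_w)$ lies in $O$. Suppose that an admissible mapping $f$ takes $\tilde O$ contactomorphically onto $O$. To \emph{insert} $\beta$ is to replace $f$ by $\beta\circ f$ on $\tilde O$. This adds one new sheet over $\Sp\setminus O$.
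\end{defi}

Bubbles exist in every domain. Move $Z_w$ conformally to $\{t=0,\ |z|=1\}$, and precompose with a contactomorphism so that the double cover becomes the identity near $\infty$. Then conjugate by a dilation and a translation. By Lemma \ref{l:flows}(1), we can moreover prescribe finitely many germs of the locus, provided that they are contact images of germs of $Z_w$.

\begin{lemma}[Walls]\label{l:wall}
Let $f\colon\Hn\to\Sp$ be admissible. Let $g=\varphi_1\cdots\varphi_m$, where $\varphi_l$ is admissible and supported in $U_l$, and put $g_l=\varphi_1\cdots\varphi_l$ and $g_0=\mathrm{id}$. Suppose that, in some metric inducing the topology of $\Hn$, all components of the sets $f^{-1}(U_l)$ have diameter less than $D$.

For $A\subset\Hn$, let $\Omega_l$ be the union of the components of $f^{-1}(U_l)$ that contain a point at distance at least $3lD$ from $A$. Let $l(x)$ be the largest index with $x\in\Omega_l$, or $0$ if there is none. Then
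\[
f_A(x)=g_{l(x)}(f(x))
\]
agrees near each point with one of the mappings $g_l\circ f$. It equals $f$ within distance $2D$ of $A$, and $g\circ f$ at distance at least $3mD$ from $A$.
\end{lemma}

\begin{proof}
Suppose that $3(l-1)D<\dist(x,A)<(3l+2)D$. Then $x\notin\Omega_j$ for $j>l$. For $j<l$, we have $x\in\Omega_j$ exactly when $f(x)\in U_j$. So in this zone $f_A$ equals $g_l\circ f$ on $\Omega_l$ and $g_{l-1}\circ f$ elsewhere. These two mappings agree near $\partial\Omega_l$, because $f(\partial\Omega_l)$ misses $U_l$. The last assertion follows in the same way.
\end{proof}

\begin{remark}[Finite type]\label{r:finite}
Several constructions below consist of infinitely many local choices. Each choice interacts with a bounded number of others, and up to specified symmetries its data belong to a finite list. We then divide the choices into finitely many classes, with no interaction inside a class. We treat the classes in turn and always make the same choice for equivalent data. The list of local configurations remains finite at each stage. We say that the result has \emph{finite type}. All its local constants are then uniform.
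\end{remark}

\section{Latt\`es mappings on spheres}\label{s:lattes}

The goal of this section is to prove Theorem \ref{t:lattes}. We obtain $F$ by lifting a symplectic mapping $\C^n\to\C P^n$. The main step is to find symplectic bilipschitz charts on symmetric products.

\subsection{Symmetric products}

Let $X_m=\C^m/S_m$ be the space of configurations of $m$ unordered points. It carries the flat quotient metric and, off the diagonals, the flat symplectic form $\omega$. The centre of mass splits it as $\C\times X_m^0$. The elementary symmetric functions give it a complex structure $J$, and we write $X_m^J$ for this complex manifold. On $X_m^0$ they are coordinates $\zeta=(\zeta_2,\dots,\zeta_m)$, in which $\C^*$ acts with weights $2,\dots,m$.

We define a second smooth structure $X_m^\omega$ by induction, using charts $\Phi_m\colon X_m^0\to\C^{m-1}$. Near a configuration with multiplicities $m_1,\dots,m_l$, the space $X_m$ is the product of the $X_{m_i}$. The centres of mass and the $\Phi_{m_i}$ form a chart there. A local diffeomorphism $\Theta$ from $X_m^\omega$ to $X_m^J$ is \emph{tame} if $\omega(v,(\Theta^*J)v)>0$ for all $v\ne0$.

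\begin{prop}\label{p:sym}
There are mappings $\Phi_m$, $\Theta_m$ and increasing constants $R_m$ with the following properties.
\begin{enumerate}
\item $\Phi_m$ is a bilipschitz homeomorphism. It commutes with positive dilations and takes rotations to the linear action with weights $2,\dots,m$. Off the origin it is a diffeomorphism for the charts built from the $\Phi_k$ with $k<m$, and $\Phi_m^*\omega_0=\omega$.
\item $\Theta_m\colon X_m^\omega\to X_m^J$ is a tame diffeomorphism. It commutes with translations and rotations, preserves the centre of mass, and moves the points of a configuration by less than $R_m/2$.
\item If a configuration consists of two parts at distance greater than $R_m$, then $\Theta_m$ acts on each part by the corresponding $\Theta_k$.
\end{enumerate}
\end{prop}

By (1) the charts are compatible, $\omega$ is a smooth symplectic form on $X_m^\omega$, and complex affine maps of $\C$ act smoothly. The function $|z|^2$ is also smooth, since a multiple of it generates the rotations.

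\begin{proof}
The case $m=1$ is trivial. Assume the statement below $m$, and work on $X_m^0$. Off the origin the structure $X_m^\omega$ is already defined.

\emph{Step 1: variable scale.} A configuration of diameter greater than $mR_{m-1}$ splits into parts at mutual distances greater than $R_{m-1}$. Apply the $\Theta_k$ to the parts and call the result $\Theta(z)$. By (3), it does not depend on the splitting. The images of the parts remain disjoint, so $\Theta$ is a tame local diffeomorphism.

We may choose the parts to have bounded diameter. Modulo translations of the parts, they then range over a compact set. Hence the taming inequality for $\Theta$ is uniform in the product charts, and the vector field
\[
\Xi=(d\Theta)^{-1}\,\partial_s\big|_{s=1}\,s\Theta(z/s)
\]
is bounded.

Let $s(z)$ be a smooth, positive, $\epsilon$-Lipschitz function of $|z|$ with $s(z)\le\epsilon|z|$, and put $\Theta^s(z)=s(z)\Theta(z/s(z))$. After rescaling so that $s=1$ at a given point, the differential there is $d\Theta\circ(\mathrm{Id}+\Xi\otimes ds)$. So for a fixed small $\epsilon$, all such $\Theta^s$ are tame local diffeomorphisms.

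Let $\Theta^c$ correspond to $s=\epsilon|z|$. It is $\C^*$-equivariant, hence a covering of $\C^{m-1}\setminus0$. It is a diffeomorphism, since this space is simply connected for $m\ge3$, while $\Theta^c$ is the identity for $m=2$.

\emph{Step 2: the chart.} Define $r(\zeta)>0$ by $\sum|\zeta_k|^2r^{-2k}=1$, and let $\psi=r^2$. The level sets of $r$ are ellipsoids, and $\log r$ changes by $\log|a|$ under $a\in\C^*$. Thus $\psi$ is strictly plurisubharmonic off the origin.

The partial derivatives $\psi_k$ of $\psi$ with respect to $|\zeta_k|^2$ are positive. The mapping
\[
\kappa_\psi(\zeta)=\big(\psi_k^{1/2}\zeta_k\big)_k
\]
satisfies $\kappa_\psi^*\omega_0=\frac i2\partial\bar\partial\psi$, as one sees in polar coordinates. It commutes with the torus action and takes the weighted dilations to the ordinary ones. As in Step 1, it is a diffeomorphism of $\C^{m-1}\setminus0$.

The forms $\Theta^c_*\omega$ and $\kappa_\psi^*\omega_0$ both tame $J$, are rotation invariant, and are homogeneous of degree $2$. The same holds for their convex combinations $\omega^{(a)}$, $0\le a\le1$. Apply Moser's argument, with primitives given by contraction with half the Euler field. The Moser field is $\C^*$-invariant, so it integrates to an equivariant isotopy $\mu_a$ taking $\Theta^c_*\omega$ to $\omega^{(a)}$. Put
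\[
\Phi_m=\kappa_\psi\circ\mu_1\circ\Theta^c,\qquad\Phi_m(0)=0 .
\]
This mapping is homogeneous and locally bilipschitz off the origin, so it is bilipschitz. This proves (1).

\emph{Step 3: the diffeomorphism.} On $\{|z|\ge1\}$ let $\Theta_m=\Theta^s$, where $s=\epsilon|z|$ near $|z|=1$ and $s=1$ for large $|z|$.

Every $\mu_a\circ\Theta^c$ is tame and homogeneous. By compactness, $\mu_{a(z)}(\Theta^c(z))$ is still a tame local diffeomorphism if $a$ varies slowly enough with $\log|z|$. Moving inwards, we pass in this way from $\Theta^c$ to $\kappa_\psi^{-1}\Phi_m$.

Finally, let $\tilde\psi$ be a regularized maximum of $\psi$ and $\epsilon'(1+|\zeta|^2)$, with $\epsilon'$ small. It is smooth, torus invariant and strictly plurisubharmonic, has positive partial derivatives $\tilde\psi_k$, and equals $\psi$ outside a tiny neighbourhood of $0$. Near the origin put $\Theta_m=\kappa_{\tilde\psi}^{-1}\Phi_m$.

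The result is a proper tame local diffeomorphism onto $\C^{m-1}$, hence a diffeomorphism. It equals $\Theta$ outside a compact set. Extend it by the identity in the centre of mass. Then (2) and (3) hold for large $R_m$.
\end{proof}

\subsection{Proof of Theorem \ref{t:lattes}}

Let $E=\C/T\Z[i]$, with $T$ much larger than $nR_{n+1}$. A configuration of $n+1$ points in $E$ splits into parts at mutual distances greater than $R_{n+1}$, each of which lifts to $\C$. So the charts and the mapping $\Theta$ are defined on $E^{n+1}/S_{n+1}$.

Let $Y$ be the set of configurations with sum zero. In the charts it is given by a linear equation on the centres of mass. With its complex structure it is $\C P^n$, by Abel's theorem. Since $\Theta$ preserves the sum, it restricts to a tame local diffeomorphism $Y\to\C P^n$, which is a diffeomorphism. The form $\Theta_*\omega$ tames $J$, so by Moser's argument it is isotopic to a multiple of the Fubini--Study form.

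We have $Y=\C^n/\mathcal G$, where $\C^n=\{z\in\C^{n+1}:\sum z_j=0\}$ and $\mathcal G$ is generated by the reflections in the mirrors $z_j-z_k\in T\Z[i]$. After rescaling $\C^n$, we obtain a mapping $p\colon\C^n\to\C P^n$ that induces a bilipschitz homeomorphism on $\C^n/\mathcal G$. Off the mirrors, it is smooth and pulls the curvature form of the Hopf bundle $\Sp\to\C P^n$ back to $\omega_0$.

For a Lipschitz loop $\gamma$ in $\C^n$, the Hopf holonomy along $p\circ\gamma$ is therefore given by $\int_\gamma\eta_0$. For loops missing the mirrors this is Stokes' theorem on a transverse spanning disc. The general case follows by uniform approximation with bounded length. Fix a point of $\Sp$ over $p(0)$. Given $x\in\Hn$, join $0$ to $x$ by a horizontal curve with projection $\gamma$, and let $F(x)$ be the endpoint of the horizontal lift of $p\circ\gamma$. This is well defined.

Let $\Gamma$ consist of the isometries of $\Hn$ that cover elements of $\mathcal G$ and preserve $F$. Every element of $\mathcal G$ has such a lift, since an arbitrary lift changes $F$ by a constant Hopf rotation. Thus the fibres of $F$ are the orbits of $\Gamma$. Horizontal curves are mapped and lifted with bounded change of length, so $\Hn/\Gamma\to\Sp$ is bilipschitz. In particular, $F$ is admissible.

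The group $\Gamma$ is generated by one vertical translation and by the lifts of the reflections that fix all points over their mirrors. Conjugation by $\delta_2$ takes the translation to its fourth power, and takes each of these lifts to another one. Hence $\delta_2$ descends to an admissible mapping $L$ of $\Sp$. From $L^k\circ F=F\circ\delta_{2^k}$ we see that the distortion of $L^k$ is bounded independently of $k$, and that every open set is eventually mapped onto $\Sp$. \qed

\section{Cancelling a zero against a pole}\label{s:cancel}

In this section we delete from a mapping two balls whose images together cover the sphere. Let $D_-=\{\|\cdot\|\le1\}$, let $D_+$ be the closure of its complement, and let $\Lambda$ be their common boundary.

\subsection{The model}

\begin{lemma}\label{l:model}
There are a segment $I\subset\{\frac12<\|\cdot\|<2\}$ of the positive $x_1$-axis, with endpoints $z_\pm$, and $2n$-discs $\Delta_\pm\subset\inte D_\pm$ with the following properties.
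\begin{enumerate}
\item $Z_\pm=\partial\Delta_\pm$ is the locus of a bubble $\beta_\pm$ in $\inte D_\pm$. The segment $I$ meets $\Delta_\pm$ only at $z_\pm\in Z_\pm$, and is not tangent to $Z_\pm$.
\item For every neighbourhood $V$ of $I$ there is a disc $\Delta$ that coincides with $\Delta_-\cup\Delta_+$ outside $V$, and whose boundary is the image of $Z_w$ under a contactomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $\phi$ with $\phi'\le\frac12$ and $\phi(x)=\frac12(x\mp1)$ for $\pm x\ge\frac12$. On the hypersurface $t=(\phi(x_1)-\frac12x_1)y_1$, the contact form restricts to a primitive of $\omega_0$ with Liouville field
\[
\phi(x_1)\partial_{x_1}+(1-\phi'(x_1))y_1\partial_{y_1}+\tfrac12\sum_{j\ge2}(x_j\partial_{x_j}+y_j\partial_{y_j}).
\]
This field is radial near the points $\pm1$ of the $x_1$-axis. Let $\Delta_\pm$ be small round discs about these points. They are left translates of discs $\{t=0,\ |z|\le r\}$, so their boundaries are loci of bubbles with small support. Let $I$ be the part of the axis between them.

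Let $\Delta$ be the union of $\Delta_\pm$ and a thin tube around $I$, with the corners rounded. The Liouville field points out of $\Delta$. Its flow, suitably reparametrized, carries $\partial\Delta$ to a large round sphere through hypersurfaces transverse to the field. Now deform $\phi$ linearly to $x/2$. The large sphere remains transverse, and it ends in $\{t=0\}$, where it is a conformal image of $Z_w$. Transversality means that all these spheres are contact submanifolds, so Lemma \ref{l:flows}(3) gives (2).

Finally, translate the picture by $3$ along the axis and apply $\delta_{1/3}$.
\end{proof}

Let $G\colon\Sp\to\Sp$ equal $\beta_\pm$ on $D_\pm$. As a branched cover, it consists of three copies of the target: a \emph{hub}, and two copies $\Sigma_\pm$ glued crosswise to the hub along $\Delta_\pm$. Let $B_+$ be the copy of $D_+$ in $\Sigma_-$, and let $B_-$ be the copy of $D_-$ in $\Sigma_+$. Put
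\[
K_0=B_+\cup G^{-1}(I)\cup B_-.
\]
Thus $K_0$ consists of two balls and an arc. The arc descends from $B_+$ to the branch point over $z_-$, ascends in the hub to the branch point over $z_+$, and descends to $B_-$.

\subsection{The surgery}

\begin{defi}\label{d:canc}
Let $f$ be admissible. A compact set $K$ is \emph{cancellable} if $K=\iota(K_0)$, where $\iota$ is an embedding of a neighbourhood of $K_0$ and $f\circ\iota=\theta\circ G$ for a contactomorphism $\theta$ of $\Sp$. We call $\iota(B_\pm)$ the \emph{balls} of $K$.
\end{defi}

Such an embedding $\iota$ is automatically admissible.

\begin{prop}\label{p:cancel}
Let $K$ be cancellable. There are arbitrarily small neighbourhoods $U$ of $K$ and admissible mappings $f'$, equal to $f$ outside a compact subset of $U$, such that
\[
f'(U)=f\big(U\setminus\iota(\inte B_+\cup\inte B_-)\big).
\]
\end{prop}

\begin{proof}
We may assume that $f=G$ and $K=K_0$. Let $U$ be any neighbourhood of $K_0$.

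We claim that a contactomorphism $\sigma$ supported in $U$ takes $K_0$ into the interior of a round ball $B\subset U$. Let $\gamma\subset K_0$ be the arc extended along the axis to the centres of the two balls. Since $I$ is not tangent to $Z_\pm$, the formula for $w$ shows that $\gamma$ consists of three isotropic arcs, each smooth up to its endpoints.

Near $B_\pm$ we use $G$ as a chart and cut off the dilation flow towards the centre. Its potential vanishes on the axis, so the cut-off flow preserves $\gamma$. It moves $K_0$ into any given neighbourhood of $\gamma$. By Lemma \ref{l:flows}(3), an end piece of $\gamma$ can be contracted along itself into any given neighbourhood of the other pieces, which stay fixed. Doing this three times proves the claim.

Choose a closed neighbourhood $V$ of $I$ so small that $\sigma$ also maps
\[
K_V=B_+\cup G^{-1}(V)\cup B_-
\]
into $\inte B$. Let $\Delta$ be as in Lemma \ref{l:model}(2), and let $G'\colon\Sp\to\Sp$ be an admissible double cover branched along $\partial\Delta$. It consists of a hub and one further copy of the target, glued along $\Delta$.

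Over $\Sp\setminus V$, identify the two hubs. Identify the lower half of $\Sigma_-$ and the upper half of $\Sigma_+$ with the corresponding halves of the second copy. This defines an admissible embedding $j\colon\Sp\setminus K_V\to\Sp$ with $G'\circ j=G$. The complement of its image is mapped by $G'$ onto $V\cup\Lambda$.

Apply Lemma \ref{l:extend} to $j\circ\sigma^{-1}$ and the round ball $\Sp\setminus\inte B$. We obtain an admissible homeomorphism $\hat\jmath$ of $\Sp$ that equals $j$ outside $\sigma^{-1}(B)$. Then $f'=G'\circ\hat\jmath$ equals $G$ there, and $f'(U)=G(U\setminus K_V)\cup V\cup\Lambda$. This is the required set.
\end{proof}

\section{Tracts and strands}\label{s:tracts}

We now construct the regions in which the mapping will approach the omitted points, and the paths along which preimages will be paired.

For a Lipschitz function $\rho\colon\Hn\to(0,1]$, let $d_\rho$ be the length metric with element $\rho^{-1}ds$. A \emph{net} is a set that meets every $d_\rho$-ball of some fixed radius and has boundedly many points in each unit ball. Fix $q\ge1$. A \emph{strand} in a net consists of a \emph{centre} $x$ and of \emph{nodes} $x_{i,t}$ in the net, for $1\le i\le q$ and $t=0,1,2,\dots$, with $x_{i,0}=x$.

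\begin{prop}\label{p:strands}
Let $\varepsilon>0$. There are an $\varepsilon$-Lipschitz function $\rho\colon\Hn\to(0,1]$ and $d_\rho$-Lipschitz functions $u_1,\dots,u_q\ge0$, with disjoint \emph{tracts} $\{u_i>0\}$, such that the following holds. For every net there are a constant $C$ and a family of strands satisfying:
\begin{enumerate}
\item $d_\rho(x_{i,t},x_{i,t+1})\le C$ and $|u_i(x_{i,t})-t|\le C$;
\item every point of the net occurs at most $C$ times as a node;
\item every point of $\Hn$ lies within $d_\rho$-distance $C$ of a node.
\end{enumerate}
This remains true if all the $u_i$ are multiplied by the same positive constant.
\end{prop}

The functions will depend on only three coordinates, so we begin in $\R^3$.

\subsection{Coloured cubes}

Let $\lambda=5(q+1)$. We use nested grids whose cubes of \emph{level} $m$ have side $\lambda^m$. A cube either has one of the colours $1,\dots,q$ or is a \emph{gap}. The children of a coloured cube inherit its colour.

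In a gap, the three axis-parallel rows of children through the position $(5i,5i,5i)$ receive the colour $i$. We call them the $i$th \emph{cross}. There is one exception. If an arm would end on a cube of another colour, we place its last child sideways, next to the penultimate one. The remaining children are gaps. Each gap thus has exactly
\[
N=\lambda^3-q(3\lambda-2)>\lambda^2
\]
children that are gaps.

There is a colouring of all levels $m\ge0$ that obeys this rule and has gaps. Indeed, start with only gaps at level $M$, translate a gap of level $0$ to the origin, and take a subsequential limit as $M\to\infty$.

Let $E_i^m$ be the union of the closed cubes of level $m$ and colour $i$. For fixed $m$, these sets are disjoint $3$-manifolds with boundary. Put
\[
\hat E_i^m=\{x:\dist_\infty(x,\R^3\setminus E_i^m)\ge\lambda^m/4\},\quad
S_i^m=\partial\hat E_i^m,\quad
W_i^m=\overline{\hat E_i^m\setminus\hat E_i^{m+1}} .
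\]
The layers $W_i^m$ exhaust $\hat E_i^0$.

The surface $S_i^m$ is parallel to $\partial E_i^m$. It is divided into \emph{patches}, one for each gap of level $m+1$. A patch runs along the $i$th cross of that gap and along those of its faces that have colour $i$. Patches are connected, and patches of gaps with a common face meet.

\begin{lemma}\label{l:conn}
For every $C$ there is $C'$, independent of $m$, such that points of $S_i^m$ at distance at most $C\lambda^m$ are joined in $S_i^m$ by a path of length at most $C'\lambda^m$.
\end{lemma}

\begin{proof}
It suffices to join the two corresponding gaps by a bounded chain of gaps with common faces. A bounded number of levels higher, their ancestors touch. Since the coloured set is a manifold, touching gaps are joined by a chain around a common vertex. A chain at one level gives a chain at the next lower level, because the gaps among the children of a gap are connected through faces and include the corner children.
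\end{proof}

\subsection{Ascending paths}

Let $\nu_i^m$ be the measure on $S_i^m$ that spreads the mass $N^{m+1}$ uniformly over each patch. Its density is comparable to $(N/\lambda^2)^m$.

\begin{lemma}\label{l:slope}
There is a function $v\colon W_i^m\to[0,1]$, equal to $0$ on $S_i^m$ and to $1$ on $S_i^{m+1}$, with $|\nabla v|\lesssim\lambda^{-m}$. There is also a measure on paths $\gamma\colon[0,1]\to W_i^m$ with $v(\gamma(s))=s$ and $|\gamma'|\lesssim\lambda^m$, such that:
\begin{enumerate}
\item the endpoints are distributed according to $\nu_i^m$ and $\nu_i^{m+1}$;
\item the occupation measure, that is, the time spent in a set integrated over all paths, has density comparable to $(N/\lambda^3)^m$.
\end{enumerate}
The constants do not depend on $m$.
\end{lemma}

\begin{proof}
The layer $W_i^m$ is a collar of $S_i^{m+1}$ together with a regular neighbourhood of the graph formed by the axes of the crosses. Every vertex of this graph is within a bounded number of edges of the collar, since every gap lies in a parent that contains a cross of colour $i$. Choose a spanning forest of bounded trees rooted in the collar, and absorb its neighbourhood into the collar. Then $W_i^m$ becomes the collar with $1$-handles of bounded size attached to its lower boundary.

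A $1$-handle on $S_i^{m+1}\times[0,1]$ has the following model. Choose disjoint segments $e,e'$ in the surface, cut along $e\times[0,\frac12]$ and $e'\times[0,\frac12]$, and reglue crosswise. Each cut opens to a disc in the lower boundary, and the regluing identifies these two discs.

By the regular neighbourhood and disc theorems \cite{RS}, the layer is PL homeomorphic to the product with one such regluing for each handle. All choices are local. By Remark \ref{r:finite}, with similarities as symmetries, the homeomorphism has bounded displacement and is uniformly locally bilipschitz at the scale $\lambda^m$.

On the model, take the second coordinate as the function, and take the vertical segments, weighted by $\nu_i^{m+1}$, as the paths. These have all the required properties, except that their lower endpoints have some other distribution $\nu'$ on $S_i^m$. Its density is comparable to that of $\nu_i^m$.

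We correct this on an additional collar of $S_i^m$. The mass $N^{m+2}$ of a patch of $S_i^{m+1}$ equals the total mass of the $N$ patches belonging to the children of its gap. So $\nu_i^m$ and $\nu'$ have a coupling at distance $\lesssim\lambda^m$. By Lemma \ref{l:conn}, coupled points lie in squares of $S_i^m$ joined by a bounded chain of squares.

Choose a point independently in each square of the chain. Use the normalized restrictions of $\nu_i^m$ and $\nu'$ in the first and last squares, and the uniform distribution in the others. Join consecutive points by segments in the unfolded pair of squares. At every time the resulting paths have density $\lesssim(N/\lambda^2)^m$ on the surface.

Let half of the mass make this journey while it crosses the first half of the collar, and the other half while it crosses the second. At every time half of the mass moves straight across, which gives the lower bound for the density.
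\end{proof}

Define $a>0$ by $\lambda^{a(Q-1)}=N/\lambda^2$. On $W_i^m$ put
\[
u_i=\sum_{k<m}\lambda^{k(1+a)}+\lambda^{m(1+a)}v,\qquad\rho=\lambda^{-a(m+v)} .
\]
Put $u_i=0$ outside $\hat E_i^0$, and $\rho=1$ outside all these sets. Then $\rho$ is Lipschitz and $|\nabla u_i|\lesssim\rho^{-1}$.

Concatenate the measures of Lemma \ref{l:slope} by conditioning on the common endpoints, and parametrize the paths by $u_i$. We obtain a measure on infinite paths of speed $\lesssim\rho$. Its occupation density on $W_i^m$ is comparable to
\begin{equation}\label{e:occ}
(N/\lambda^3)^m\lambda^{m(1+a)}=\lambda^{maQ}\approx\rho^{-Q}.
\end{equation}
For every colour, each gap of level $1$ emits the same mass $N$ from its patch. Dilating the whole picture by a large factor makes the Lipschitz constant of $\rho$ as small as we wish. It changes only the constants in the other estimates.

\subsection{Proof of Proposition \ref{p:strands}}\label{ss:discrete}

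Since $n\ge2$, we may pull $\rho$ and the $u_i$ back by the projection $(x_1,y_1,x_2)\colon\Hn\to\R^3$. Lift each path horizontally, keeping the other coordinates of $\C^n$ constant, and distribute the initial point by Lebesgue measure on the fibre. Such lifting preserves the measure on the fibres. So \eqref{e:occ} holds in $\Hn$, and every unit $d_\rho$-ball inside a tract has occupation measure comparable to $1$.

Cut the preimages of the gaps of level $1$ into pieces of equal volume and bounded diameter, and call these pieces \emph{sources}. Begin each path with a horizontal segment from a uniformly chosen point of its gap. Then every source emits the same mass, for every colour.

Assign each point of $\Hn$ to a nearest point of the net. For each colour, the positions of the paths at integer times define a flow in a locally finite network. Its vertices are the sources and the pairs (net point, time).

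Since the paths have bounded $d_\rho$-speed, the upper bound in \eqref{e:occ} bounds the flow through each vertex. A net point $x$ is used only at times $t$ with $|u_i(x)-t|\le C$. The lower bound shows that near every unit ball inside a tract some vertex carries flow at least $c>0$. All other points of $\Hn$ are within bounded distance of a source.

Multiply the flows by a common constant so that $c\ge1$ and each source emits an integer amount. By the integrality theorem for flows, there is an integer flow with the same sources in which the flow through each edge and each vertex is rounded up or down. (Apply the theorem to finite parts of the network, with the rest contracted to one vertex, and pass to a limit.)

Decompose the integer flows into paths. At each source, group the paths into $q$-tuples containing one path of each colour, and take a nearby net point as the centre. These strands satisfy (1)--(3). Multiplying the $u_i$ by a constant only changes the unit of time. \qed

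\section{Mappings that omit points}\label{s:proof}

We first describe the plan in a familiar setting. The example serves only as motivation.

\begin{example}
In the plane, consider $e^{\epsilon x}\wp(z)$, where $\wp$ is an elliptic function. Away from the zeros and poles of $\wp$ it has the size of an exponential. A small disc about a pole covers a neighbourhood of $\infty$, and a small disc about a zero far enough to the right covers the complement of that neighbourhood. If all such pairs of discs could be deleted, the mapping would omit $0$ and $\infty$. This cannot be done in the plane, but Proposition \ref{p:cancel} does it in $\Hn$.
\end{example}

Let $P=\{p_1,\dots,p_q\}$. For each $i$ choose conformal coordinates $\Sp=\Hn\cup\{\infty\}$ in which $p_i=\infty$. In these coordinates let $o_i$ be the origin, $\tau_i=\delta_2$, and $h_i=\log_2\|\cdot\|$. We normalize so that the balls $\{h_i\ge0\}$ are disjoint.

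\subsection{Prescribing the scale}

Let $F$ and $L$ be as in Theorem \ref{t:lattes}, and put $F_k=F\circ\delta_{2^k}$, so that $F_{k+1}=L\circ F_k$. As $F$ is discrete and $\Gamma$ is cocompact, the components of the $F$-preimages of sufficiently small sets have diameter less than $1$. Factor $L$ by Proposition \ref{p:trap} into $m$ mappings supported in such sets.

Take $\rho$ and $u_i$ from Proposition \ref{p:strands} with $\varepsilon<1/(6m)$, and let $A_k=\{\rho\ge2^{-k}\}$. The distance from $A_k$ to the complement of $A_{k+1}$ exceeds $3m2^{-k}$. By Lemma \ref{l:wall}, the formulas
\[
f_1=F\ \text{ on }A_0,\qquad f_1=(F_k)_{A_k}\ \text{ on }A_{k+1}\setminus A_k
\]
define an admissible mapping $f_1\colon\Hn\to\Sp$.

From now on, distances in $\Hn$ refer to $d_\rho$. Our symmetries in the sense of Remark \ref{r:finite} are the dilations $\delta_{2^k}$ and the group $\Gamma$ in the source, and the powers of $\tau_i$ in the target when we work in the $i$th tract. All of them are conformal.

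On a ball of given radius, $f_1$ is determined by a bounded number of choices of components. So it has finite type. In particular, the components of the $f_1$-preimages of small balls have diameter less than $1$, and each of them covers its ball. It follows that every fibre of $f_1$ is a net.

Locally, $f_1$ is some $F_k$ followed by one of finitely many admissible mappings of $\Sp$. Its non-regular values therefore lie in a compact null set, and some small ball is evenly covered by regular points.

\subsection{Prescribing the height}

Let $X$ be the closure of the set of all points $\tau_i^{-k}(p_j)$ with $k\ge0$, together with the $o_i$. The union of the sets $\tau_i^s(X)$ with $0\le s\le1$ is compact and nowhere dense. After composing $f_1$ with a conformal map, we may assume that it lies in an evenly covered open ball $B_0$. The components of $f_1^{-1}(B_0)$ have diameter less than $1$. We call them \emph{beads}.

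Cut off the potential of the flow $\tau_i^s$ inside $B_0$. We obtain a contactomorphism $\varphi_1$, supported in $B_0$, that agrees with $\tau_i$ near $X$. The mapping $\varphi_1^{-1}\tau_i$ is the end of an isotopy that is stationary near $X$. By Lemma \ref{l:flows}(2),
\[
\tau_i=\varphi_1\varphi_2\cdots\varphi_{m'},
\]
where $\varphi_2,\dots,\varphi_{m'}$ are supported in small sets that miss a fixed neighbourhood $B_1\subset B_0$ of $X$.

Multiply the $u_i$ by a constant so that their Lipschitz constants are less than $1/(3m')$, for all the numbers $m'$ that occur. Apply Lemma \ref{l:wall} to these factorizations, and put
\[
f_2=\tau_i^k\circ(f_1)_{\{u_i\le k\}}\quad\text{on }\{k<u_i\le k+1\},\qquad k=0,1,2,\dots
\]
Outside the tracts put $f_2=f_1$. Then $f_2$ is admissible and of finite type.

Locally in the $i$th tract, $f_2=\tau_i^k\circ g\circ f_1$ with $|k-u_i|\le1$. Here $g$ is one of finitely many contactomorphisms, and on $B_1$ it equals either the identity or $\tau_i$. Only $\varphi_1$ moves points of $B_1$, and it is switched on for a whole bead at once. Hence on the part of a bead over $B_1$ we have $f_2=\tau_i^k\circ f_1$ with a single $k$.

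Mark in each bead $b$ the point over a fixed point of $B_0\setminus X$, and write $u_j(b)$ for the value of $u_j$ there. For a large constant $C$, the preceding paragraph gives the following.

\begin{enumerate}
\item[(C1)] For each $j$, the bead $b$ contains an \emph{upper $j$-cap}. This is a closed ball of regular points mapped bijectively onto $\{h_j\ge u_j(b)+C\}$. If $u_i(b)\ge C$, the bead also contains a \emph{lower cap}, mapped in the same way onto $\{h_i\le u_i(b)-C\}$. The lower cap contains the upper $j$-caps with $j\ne i$. Apart from this, the caps are disjoint.
\item[(C2)] Outside the upper $j$-caps, $h_j\circ f_2\le u_j+2C$. At points with $u_i\ge2C$ outside the lower caps, $h_i\circ f_2\ge u_i-2C$.
\end{enumerate}

In particular, all preimages of $P$ lie in caps.

We can also create \emph{extra beads}. Insert a tiny bubble at a regular point outside the caps, close to a marked point. After a fixed enlargement of $C$, the new sheet has caps as in (C1), and (C2) remains true.

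\subsection{Chains of beads}

Apply Proposition \ref{p:strands} to the net of marked points, and assign each bead to a nearby node. Enlarge $C$ so that $|u_i(b)-t|\le C$ whenever $b$ is assigned to $x_{i,t}$, and so that $|u_i-t|\le C$ within distance $2$ of a shortest path between consecutive nodes, or between a bead and its node. Then fix an integer $\ell\ge100C$ divisible by $4$.

A \emph{chain} consists of a \emph{central} bead $b_0$ and, for each $i$, beads $b_{i,1},b_{i,2},\dots$ with integer \emph{levels} $t_{i,k}=t_{i,1}+(k-1)\ell$. We require consecutive beads to be at bounded distance along a strand, and
\[
t_{i,1}\ge\ell,\qquad|u_i(b_{i,k})-t_{i,k}|\le C,\qquad u_i(b_0)\le t_{i,1}-\ell+C .
\]

\begin{lemma}
After boundedly many extra beads are added near each node, the beads can be partitioned into chains, with bounded overlap.
\end{lemma}

\begin{proof}
At most $M$ beads are assigned to each node, for some constant $M$. For each strand and each $r$ with $\ell\le r<2\ell$, form $M$ chains with levels $r,r+\ell,\dots$ in every tract. Distribute the beads assigned to the nodes at these times among the $M$ chains.

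For each bead assigned to a node with $t<\ell$, form one more chain along the same strand, with this bead as its central bead and with levels $2\ell,3\ell,\dots$. Fill all vacant positions with extra beads.
\end{proof}

We keep the name $f_2$ for the resulting mapping. It still has finite type.

\subsection{Proof of Theorem \ref{t:main}}

We cancel the upper cap of each bead against the lower cap of its successor. The hubs for these cancellations will be new sheets, which are in turn cancelled against each other. Let $I$, $Z_\pm$ and $D_\pm$ be as in \S\ref{s:cancel}, in the coordinates belonging to $p_i$.

\emph{Step 1: links.} Consider a bead of level $t$ in the $i$th tract and its predecessor. We call this pair a \emph{link}, and put $\theta=\tau_i^{t-\ell/2}$.

Lift $\theta(D_+\cup I)$ to the upper $i$-cap of the predecessor, and lift $\theta(D_-\cup I)$ to the lower cap of the bead. The point over $\theta(z_-)$ in the first lift and the point over $\theta(z_+)$ in the second are the \emph{ends} of the link. The lifted balls, taken over all links, are disjoint. Their interiors contain all preimages of $P$.

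\emph{Step 2: junctions.} Near each non-central bead, say of level $t$ in the $i$th tract, choose a small ball of regular points outside the caps on which $f_2$ is injective. By (C2), its image lies in $\{|h_i-t|\le4C\}$. Choose a contactomorphism $\theta_0$, supported in the shell
\[
A=\{|h_i-t|<\ell/4\},
\]
that takes $\tau_i^t(I)$ into this image. Lift $\theta_0\tau_i^t(I)$ to the ball. The lifted segment is the \emph{junction} at this bead. Its \emph{lower} and \emph{upper ends} correspond to $z_-$ and $z_+$.

\emph{Step 3: arcs.} For each link between non-central beads, choose an isotropic arc of regular points that passes through four points: the two ends of the link, the upper end of the junction at its first bead, and the lower end of the junction at its second bead. For each central bead, choose one such arc through the ends of its $q$ links and the lower ends of the $q$ following junctions.

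The arcs follow the strand and stay outside the caps, except for excursions to the ends of their own links. The arc of a central bead may also enter the lower cap of that bead. Such arcs exist, because removing disjoint interior closed balls and the non-regular points does not disconnect a domain.

By general position we arrange the following. The arcs are disjoint, and meet the lifted sets of Steps 1 and 2 only at their own prescribed points. The image of each arc is embedded, and meets the segments of its own links and junctions only at the images of the prescribed points. The two arcs at a junction have disjoint images.

Consider a junction of level $t$. Let $\gamma_-$ and $\gamma_+$ be the images of the arcs through its lower and upper ends. By (C2), we have $h_i\le t+5C$ on $\gamma_-$ and $h_i\ge t-5C$ on $\gamma_+$. We claim that there is a contactomorphism $\theta$, equal to $\theta_0\tau_i^t$ near $I$ and to $\tau_i^t$ outside $\tau_i^{-t}(A)$, such that
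\begin{equation}\label{e:sep}
\gamma_-\subset\theta(\inte D_-),\qquad\gamma_+\subset\theta(\inte D_+).
\end{equation}

To see this, apply $\theta_0^{-1}$ to the picture. The points of $\gamma_-$ with $h_i\ge t$ then lie in finitely many disjoint subarcs contained in $A$. We choose these subarcs to miss the segment and to have their endpoints in $\{h_i<t\}$. Each can be replaced by an isotropic arc in $A\cap\{h_i<t\}$ with the same end germs, disjoint from everything else.

The shell remains simply connected when finitely many arcs are removed from it. So Lemma \ref{l:flows}(4) realizes each replacement by a contact isotopy of $A$ that fixes the remaining arcs and a neighbourhood of the segment. Treat $\gamma_+$ in the same way. This proves the claim.

\emph{Step 4: hubs.} Choose disjoint thin neighbourhoods of the arcs, each mapped contactomorphically by $f_2$ onto a domain $O$. We make them so thin that \eqref{e:sep} holds with the closures of these domains in place of $\gamma_\pm$. We also make each $O$ meet the segments of its own links and junctions only in short end pieces.

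Insert a bubble in each $O$. At every prescribed point $\theta(z_\pm)$, we give its locus the germ of $\theta(Z_\pm)$, where $\theta$ belongs to the link or junction in question. By general position, the locus has no other point on these segments. Call the new mapping $f_3$, and call the new sheets \emph{auxiliary}.

Every link now gives a cancellable set. It consists of the two lifted sets of Step 1 and of the lift of $\theta(I)$ through the auxiliary sheet, which plays the role of the hub.

Every junction also gives a cancellable set. Its hub segment is the junction itself. Its other parts are the lift of $\theta(D_+\cup I)$ to the auxiliary sheet attached at the lower end, and the lift of $\theta(D_-\cup I)$ to the auxiliary sheet attached at the upper end. These balls consist of regular points, by \eqref{e:sep}.

In both cases $f_3$ is a local contactomorphism along the set, except at two points. There it is the double cover branched along $\theta(Z_\pm)$. The local identifications with $\theta\circ G$ therefore fit together to an embedding $\iota$ as in Definition \ref{d:canc}.

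The cancellable sets are pairwise disjoint. In the original sheets this holds by construction. In an auxiliary sheet, the segments of links lie within height $1$ of the middle of their links. The sets belonging to a junction reach at most $\ell/4$ beyond its level.

\emph{Step 5: cancellation.} Apply Proposition \ref{p:cancel} to all these sets, in disjoint neighbourhoods. We obtain an admissible mapping $f\colon\Hn\to\Sp$. Its image is the $f_3$-image of the complement of the open cancelled balls.

These balls contain all preimages of $P$. For the beads this was noted in Step 1. A central auxiliary sheet loses a ball about each $p_i$. Any other auxiliary sheet in the $i$th tract loses a ball about $p_i$ and a ball containing all the other $p_j$. On the other hand, what remains of the bubbles of a single chain covers $\Sp\setminus P$. Hence $f(\Hn)=\Sp\setminus P$.

Each choice in Steps 1--5 takes place within a bounded distance of a bead and interacts with boundedly many others. At large levels, the requirements in the $i$th tract refer only to $h_i$ and are invariant under $\tau_i$. By Remark \ref{r:finite}, we can make the choices so that $f$ has finite type. Thus, up to conformal changes of coordinates in source and target, $f$ agrees on every unit ball with one of finitely many admissible mappings, restricted to a compact set. Its distortion is therefore bounded, and $f$ is quasiregular.

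For the last statement of the theorem, add $\infty$ to the given finite subset of $\Hn$. \qed

\end{document}
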